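\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The $p$-torsion function near its maximum]{The shape of the $p$-torsion function of a convex plane domain near its maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$p$-Laplacian; torsion function; monotonicity formula; blow-up; precise asymptotics.}
\subjclass[2020]{35J92 (primary), 35B40, 35B38 (secondary)}

\begin{abstract}
We determine the asymptotic shape of the level curves of the $p$-torsion function of a bounded convex plane domain as they contract to the maximum point. For $p=2$ these curves are asymptotically ellipses. By means of a monotonicity formula for the planar equation $\Delta_pU=\mathrm{const}$, valid for every $p>1$, we prove the following: (1) If $p<2$, the level curves become round in every domain. (2) If $p>2$, they become round, or approach one of finitely many lobed shapes, or degenerate to a needle. (3) The needle occurs for an open and dense set of domains, which contains all noncircular ellipses. At depth $\delta$ below the maximum its axes have orders $\delta^{1/2}$ and $\delta^{(p-1)/p}$, its largest curvature has order $\delta^{-(p-1)/2}$, and its tips converge to a translating solution.
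\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Omega\subset\RR^2$ be a bounded convex domain, let $1<p<\infty$, and set $q=p/(p-1)$. The \emph{$p$-torsion function} of $\Omega$ is the weak solution of
\begin{equation}\label{eq:torsion}
 -\Delta_pu:=-\dv\left(|\nabla u|^{p-2}\nabla u\right)=2\quad\text{in }\Omega,\qquad u=0\quad\text{on }\p\Omega .
\end{equation}
It is the stress function of a bar in torsional creep, and the velocity of a power-law fluid flowing through a pipe. The constant $2$ is a normalization. We write $M=\max u$, and we study the sets
\[
 K_\delta=\{u\ge M-\delta\}
\]
as $\delta\searrow0$.

For $p=2$, the work of Makar-Limanov \cite{ML} shows that these sets are convex and that the maximum is nondegenerate. By Taylor's formula, $\delta^{-1/2}K_\delta$ then converges, after a translation, to an ellipse. For general $p$, Sakaguchi \cite{Sak} proved that $u^{1/q}$ is concave, so that $K_\delta$ is again convex. Borrelli, Mosconi and Squassina \cite{BMS} proved that the maximum point is unique. For $p>2$, Ara\'ujo, Teixeira and Urbano \cite{ATU} proved that planar solutions with bounded right-hand side have the optimal regularity $C^{1,q-1}$. These results do not determine the shape of $K_\delta$. When $p\neq2$ the equation degenerates or becomes singular at the maximum, and there is no Taylor expansion to appeal to.

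The usual substitute for such an expansion is a blow-up analysis. For $p=2$, Weiss's monotonicity formula \cite{Wei} shows that blow-ups are homogeneous, but that formula relies on the energy being quadratic. Critical points of planar $p$-harmonic functions are understood through the hodograph transformation \cite{IM}, which no longer linearizes the equation once a source is present. To our knowledge, the following questions have been open for every $p\ne2$: Are the blow-ups of \eqref{eq:torsion} homogeneous? Do the sets $K_\delta$ become round, and if not, what shape do they take? We answer both.

We place the origin at a maximum point, write $z=(x,y)$, and set $U=M-u$. Then
\begin{equation}\label{eq:U}
 \Delta_pU=2,
\end{equation}
and this equation is preserved by the rescaling $U_r(z)=r^{-q}U(rz)$. A \emph{blow-up} is a $C^1_{loc}$ limit of $U_{r_j}$ along a sequence $r_j\to0$. Two homogeneous solutions are evident, namely the \emph{round} one and the \emph{flat} one:
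\[
 U_\circ(z)=\frac{|z|^q}{q},\qquad F_e(z)=\frac{|2z\cdot e|^q}{2q}\quad(|e|=1).
\]
In Section \ref{formal} we find one more, denoted by $H_\ell$, for each integer $\ell$ with $3\le\ell<\sqrt{2p}$. It is positive away from the origin, and its level curves are convex with $\ell$-fold symmetry. We say that $U$ is \emph{round}, \emph{$\ell$-lobed}, or \emph{flat} if all of its blow-ups are rotations of $U_\circ$, $H_\ell$, or $F_e$, respectively.

In the round and lobed cases, $\delta^{-1/q}K_\delta$ converges up to rotations to the disc $\{U_\circ\le1\}$ or to $\{H_\ell\le 1\}$, and the curvature $k$ of $\p K_\delta$ grows at the scale-invariant rate $\delta^{-(p-1)/p}$. In the flat case $K_\delta$ degenerates to a needle. Our main result is as follows.

\begin{thm}\label{thmmain}
Let $\Omega\subset\RR^2$ be a bounded convex domain.
\begin{enumerate}
\item[(A)] If $1<p<2$, then $U$ is round.
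\item[(B)] If $p>2$, then $U$ is round, flat, or $\ell$-lobed with $3\le\ell<\sqrt{2p}$, and each of these cases occurs. The set $\mathscr G$ of domains for which $U$ is flat is open and dense in the Hausdorff topology. It contains every domain whose boundary meets each circle in at most four points, and in particular every noncircular ellipse.
\item[(C)] If $p>2$ and $\Omega\in\mathscr G$, then there is a constant $\kappa>0$ such that, after a fixed rotation, the following hold as $\delta\searrow0$, with $\lambda_\delta=(4\kappa\delta)^{(p-1)/2}$.
\begin{enumerate}
\item[(1)] The curvature grows faster than the scale-invariant rate:
\[
 \max_{\p K_\delta}k=(2+o(1))\,(4\kappa\delta)^{-(p-1)/2}.
\]
\item[(2)] Let the tip $z_\delta$ be a point of $K_\delta$ at which $x$ is largest. Then $\lambda_\delta^{-1}(\p K_\delta-z_\delta)$ converges smoothly on compact sets to the curve $x=-G(y)$, where $G$ is defined in \eqref{eq:G}. The other tip converges to the mirror image of this curve.
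\item[(3)] As $z\to0$,
\begin{equation}\label{eq:expansion}
 U(z)=\frac{|2y|^q}{2q}+\kappa\Big(x^2-\frac{y^2}{2p-3}\Big)+o(|z|^2).
\end{equation}
Hence, if $x$ is divided by $(\delta/\kappa)^{1/2}$ and $y$ by $\frac12(2q\delta)^{1/q}$, then $K_\delta$ converges to $\{x^2+|y|^q\le1\}$.
\end{enumerate}
\end{enumerate}
\end{thm}

The first step of the proof requires no convexity.

\begin{thm}\label{thmhom}
Let $1<p<\infty$, and let $U$ solve \eqref{eq:U} near $0\in\RR^2$, with $U(0)=0$ and $|\nabla U(z)|\le C|z|^{q-1}$. Then every blow-up of $U$ is homogeneous of degree $q$.
\end{thm}

By \cite{ATU}, the gradient bound holds at every critical point when $p>2$.

In outline, the argument is this. In logarithmic polar coordinates, \eqref{eq:U} becomes a first-order system whose stationary solutions obey a planar ODE. This ODE has an explicit first integral, and is therefore Hamiltonian for a suitable area form. The associated action is monotone in the radius, which gives Theorem \ref{thmhom}. This way of producing a Lyapunov function follows Zelenyak's construction for parabolic equations on an interval \cite{Zel} and the energy identity of Floer theory \cite{Flo}. The same formula excludes flat blow-ups when $p<2$. When $p>2$, we analyze flat points in an exterior and an interior region, and we prove that they are generic by counting sign changes.

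Homogeneous solutions in the plane were studied by Aronsson \cite{Aro} for $p$-harmonic functions, and by Lee and Shahgholian \cite{LS} for the $p$-obstacle problem. For the solutions needed here, the ODE turns out to be equivalent to the equation for curves shrinking homothetically with speed $k^{1/(2p-1)}$, and we can use Andrews's classification \cite{And03}. The value $p=2$ corresponds to the affine-invariant power $1/3$, below which Andrews found generic degeneration of the flow \cite{And02}. We do not prove that the orientation converges in the lobed case, and our method is confined to two dimensions.

The model solutions are constructed in Section \ref{formal}. Section \ref{monotone} contains the monotonicity formula and its consequences. In Section \ref{needle} we derive the asymptotics at a flat point, and in Section \ref{count} we compare pairs of solutions. Section \ref{proof} assembles the proof of Theorem \ref{thmmain}.

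\section{Homogeneous solutions and the formal needle}\label{formal}

Let $S(\xi)=|\xi|^{p-2}\xi$ and $\sigma=S(\nabla U)$, so that $\nabla U=|\sigma|^{q-2}\sigma$. We identify $\RR^2$ with $\mathbb C$ and define
\[
 z=e^{t+i\theta},\qquad w=a+ib=\frac{\sigma}{z},\qquad \alpha+i\beta=|w|^{q-2}w .
\]
Solutions of \eqref{eq:U} are smooth where $w\ne0$. There the equations $\dv\sigma=2$ and $\operatorname{curl}\nabla U=0$ read
\begin{equation}\label{eq:system}
 a_t+b_\theta=2(1-a),\qquad \alpha_\theta-\beta_t=q\beta .
\end{equation}

\subsection{Homogeneous solutions}
A solution with $U(0)=0$ is homogeneous of degree $q$ exactly when $w$ is independent of $t$. In that case $U=|z|^q\alpha(\theta)/q$, and
\begin{equation}\label{eq:ode}
 b_\theta=2(1-a),\qquad\alpha_\theta=q\beta .
\end{equation}
On the $w$-plane we define the continuous functions
\[
 N=4-4a+q|w|^2\ge\frac4p,\qquad \rho=4N^{-1-q/2},\qquad E=\frac{|w|^{q-2}(2a-|w|^2)}{N^{q/2}} .
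\]
The function $E$ is positive exactly on the disc $\mathbb D=\{|w-1|<1\}$, and it vanishes exactly on $\p\mathbb D$, which contains $w=0$. It is a first integral of \eqref{eq:ode}, by the following identity.

\begin{lemma}\label{lem:dE}
For $w\ne0$,
\begin{equation}\label{eq:dE}
 dE=\rho\,\big[\,2(1-a)\,d\alpha-q\beta\,db\,\big].
\end{equation}
\end{lemma}

\begin{proof}
Put $Q=|w|^q$, so that $E=(2\alpha-Q)N^{-q/2}$. We have
\begin{gather*}
 dQ=q(\alpha\,da+\beta\,db),\qquad dN=-4\,da+2|w|^{2-q}dQ,\\
 q|w|^2d\alpha=qQ\,da+(q-2)a\,dQ .
\end{gather*}
Therefore
\begin{align*}
 N^{1+q/2}dE&=N(2\,d\alpha-dQ)+2q(2\alpha-Q)\,da-q(2a-|w|^2)\,dQ\\
 &=8(1-a)\,d\alpha+4q\alpha\,da-4\,dQ\\
 &=8(1-a)\,d\alpha-4q\beta\,db.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:zeta}
In $\mathbb D$, the system \eqref{eq:ode} is equivalent, by a change of variables which preserves periods, to
\begin{equation}\label{eq:zeta}
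 \zeta''+\zeta=\zeta^{1-2p},\qquad\zeta>0 .
\end{equation}
The maximum of $E$ is $E(1)$. For $0<s<E(1)$, the set $\{E=s\}$ is a closed orbit bounding the topological disc $\{E>s\}$. If $p<2$, its period satisfies $T(s)>\pi$.
\end{lemma}

\begin{proof}
Let $\psi=\arg w\in(-\frac\pi2,\frac\pi2)$, and let $\varphi=\theta+\psi$ be the direction of $\sigma$. Write $2/w-1=X+iY$. This maps $\mathbb D$ onto $\{X>0\}$, with
\[
 X+1=\frac{2\cos\psi}{|w|},\qquad Y=-(X+1)\tan\psi .
\]
Solving \eqref{eq:ode} for the derivatives of $|w|$ and $\varphi$ gives
\[
 (\log|w|)_\theta=\big(1+(p-1)\varphi_\theta\big)\tan\psi,\qquad
 \varphi_\theta=\frac{X}{\cos^2\psi+(p-1)\sin^2\psi}>0 .
\]
We may thus use $\varphi$ as the independent variable. With $'=d/d\varphi$ and $\psi'=1-\theta'$, we obtain
\[
 X'=pY,\qquad XY'=1-X^2+(p-1)Y^2 .
\]
Hence $\zeta=X^{1/p}$ satisfies $\zeta'=Y\zeta^{1-p}$ and \eqref{eq:zeta}. The map $w\mapsto(\zeta,\zeta')$ is a diffeomorphism of $\mathbb D$ onto a half-plane, and $\theta$ and $\varphi$ increase by the same amount around a closed orbit. Moreover,
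\[
 \zeta'^2+\zeta^2+\frac{\zeta^{2-2p}}{p-1}=X^{-2/q}\frac{N}{|w|^2}=E^{-2/q}.
\]
The left side is a proper, strictly convex function on the half-plane, with its minimum at $(1,0)$, that is, at $w=1$. This proves the assertions about the level sets.

Finally, differentiation shows that $g=(\zeta^2)'$ satisfies
\[
 g''+\big(4+2(p-2)\zeta^{-2p}\big)g=0 .
\]
Consecutive zeros of $g$ are $T/2$ apart. If $p<2$, Sturm's comparison theorem gives $T/2>\pi/2$.
\end{proof}

The positive $2\pi$-periodic solutions of \eqref{eq:zeta} are the support functions of the embedded closed curves that shrink homothetically with speed $k^{1/(2p-1)}$. Andrews \cite{And03} proved that, for $p\ne2$, they are the following, up to translation of $\varphi$: the constant $1$, and exactly one solution of least period $2\pi/\ell$ for each integer $\ell$ with $3\le\ell<\sqrt{2p}$. We let $H_\ell$ be the corresponding homogeneous solution of \eqref{eq:U}. It is positive away from the origin because $\alpha>0$ in $\mathbb D$, and its level curves are convex because $\varphi_\theta>0$.

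\begin{prop}\label{prop:list}
Let $p\ne2$. An entire solution of \eqref{eq:U} that is homogeneous of degree $q$ and has $w\in\overline{\mathbb D}$ is a rotation of $U_\circ$, of $F_e$, or of some $H_\ell$.
\end{prop}

\begin{proof}
The continuous function $E(w(\theta))$ is locally constant where it is nonzero, so it is constant. If the constant is positive, we apply Lemma \ref{lem:zeta} and Andrews's theorem.

Suppose that it is zero. Where $w\ne0$, write $w=1+e^{i\tau}$ with $|\tau|<\pi$. The first equation in \eqref{eq:ode} gives $(\tau_\theta+2)\cos\tau=0$, and the second prevents $\cos\tau$ from vanishing on an interval. Thus $\tau_\theta=-2$. Each component of $\{w\neq0\}$ is therefore an arc of length $\pi$, on which
\begin{equation}\label{eq:flatloop}
 w=1+e^{-2i(\theta-\theta_0)},\qquad\text{that is,}\qquad \sigma=2(z\cdot e)e\quad\text{with } e=(\cos\theta_0,\sin\theta_0).
\end{equation}
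Since $\dv\sigma=2$, the field $\sigma$ vanishes on no open set. So there are exactly two such arcs, they are opposite, and the solution is $F_e$.
\end{proof}

\subsection{The formal needle}
This subsection explains part (C) of the main theorem. Only the definition \eqref{eq:G} is used later. We separate an exterior region from a tip region, as Angenent and Vel\'azquez \cite{AV} do for degenerate neckpinches in mean curvature flow. From now on we write
\[
 F=F_{(0,1)}=\frac{|2y|^q}{2q},\qquad \mu=2-q=\frac{p-2}{p-1}.
\]

In the \emph{exterior region}, where $|U_x|\ll|U_y|$, we drop the $x$-derivatives from \eqref{eq:U}. The resulting ODE in $y$ has the solutions $U=F(y)+j(x)$, with $j$ arbitrary. The neglected term is of size $|y|^\mu j''(x)$. For $j=\kappa x^2$, it is small near the origin precisely when $p>2$.

The approximation fails in the \emph{interior region}, where $|y|$ is at most of order $|j'(x)|^{p-1}$. On this scale $U_x$ is nearly constant, and the appropriate model is the exact solution $x+G(y)$, where
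\begin{equation}\label{eq:G}
 \big(1+G'^2\big)^{(p-2)/2}G'=2y,\qquad G(0)=0 .
\end{equation}
Its level curves are translates of one another, with curvature $G''(0)=2$ at the tip. Since $G/F\to1$ as $|y|\to\infty$, the two regions match. At the tip of $K_\delta$ we have $|j'|^{p-1}=\lambda_\delta$, which predicts the curvature $2/\lambda_\delta$.

\section{The monotonicity formula and blow-ups}\label{monotone}

We use the following standard facts without further comment. Solutions of \eqref{eq:U} obey the weak comparison principle and interior H\"older estimates for the gradient \cite{DiB,Tol}. Locally uniform convergence of solutions therefore implies $C^1_{loc}$ convergence. By Schauder theory, the convergence is smooth wherever the gradient of the limit is nonzero. Near such points, the difference of two solutions that are close to the limit satisfies a linear uniformly elliptic equation with uniformly smooth coefficients.

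\subsection{The monotonicity formula}
By \eqref{eq:system} and \eqref{eq:dE}, every solution satisfies
\begin{equation}\label{eq:pointwise}
 E_t-\rho\,(\alpha_tb_\theta-\alpha_\theta b_t)=\rho\,(a_t\alpha_t+b_t\beta_t)\ge c_q\,\rho\,|w|^{q-2}|w_t|^2
\end{equation}
where $w\ne0$, with $c_q=\min\{1,q-1\}$.

We localize this identity so that the critical points of $U$ play no role. Let $0\le\eta\in C_c^\infty(\RR\setminus\{0\})$ and $\hat\eta(s)=\int_0^s\eta$. The form
\[
 \omega=\eta(E)\,\rho\,d\alpha\wedge db
\]
is smooth on the $w$-plane and vanishes near $w=0$. It has a smooth primitive $\vartheta$. Near $w=0$ this primitive is exact, so after subtracting an exact form we may assume that $\vartheta$ vanishes there. The pullbacks of $\omega$, $\vartheta$ and $\hat\eta(E)$ by $w$ are then smooth on the whole $(t,\theta)$-cylinder.

\begin{prop}[Monotonicity formula]\label{prop:mono}
Let $U$ solve \eqref{eq:U} in a disc about the origin, and let
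\[
 \mathcal A(t)=\int_0^{2\pi}\big[\hat\eta(E(w))-\vartheta(w_\theta)\big]\,d\theta .
\]
Then
\[
 \mathcal A'(t)=\int_0^{2\pi}\eta(E)\,\rho\,(a_t\alpha_t+b_t\beta_t)\,d\theta\ge0 .
\]
\end{prop}

\begin{proof}
We have $\frac d{dt}\int\vartheta(w_\theta)\,d\theta=\int\omega(w_t,w_\theta)\,d\theta$. Now multiply \eqref{eq:pointwise} by $\eta(E)$ and integrate in $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmhom}]
By hypothesis $w$ is bounded. The interior estimates for $U_r$ bound $w_\theta$ on each set $\{|w|\ge\epsilon\}$, uniformly as $t\to-\infty$. Hence $\mathcal A$ is bounded, and $\mathcal A'$ is integrable near $-\infty$.

From here on, let $w$ be the function belonging to a blow-up. Since $\eta$ is arbitrary, it follows that $w_t=0$ on $\{E(w)\ne0\}$. On this set \eqref{eq:ode} holds, so $E(w)$ is locally constant there. By continuity, $E(w)$ is constant on the cylinder.

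If the constant is nonzero, we are done. If it is zero, then $w$ takes its values in the curve $\p\mathbb D$. Both terms on the left of \eqref{eq:pointwise} then vanish, so $w_t=0$ wherever $w\ne0$. By continuity, $w$ is independent of $t$.
\end{proof}

\subsection{Blow-ups in a convex domain}
We return to the torsion function, which is continuous on $\overline\Omega$. If
\[
 (1-\epsilon)\Omega\subset\tilde\Omega\subset(1+\epsilon)\Omega,
\]
then the torsion function of $\tilde\Omega$ lies between two rescalings of $u$. Thus $u$, extended by zero, depends continuously on $\Omega$ in the uniform norm.

In particular, Sakaguchi's theorem that $u^{1/q}$ is concave passes from smooth convex domains to all bounded convex domains. We use it in the following form:
\begin{equation}\label{eq:Phi}
 \Phi(U)\text{ is convex},\qquad\text{where }\ \Phi(s)=qM\big(1-(1-s/M)^{1/q}\big).
\end{equation}
Note that $\Phi(0)=0$ and $\Phi'(0)=1$. The critical set of $U$ is therefore the compact convex set $Z=\{U=0\}$. By \eqref{eq:U} it has no interior, so it is a point or a segment.

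\begin{lemma}\label{lem:convex}
Let $\Pi=2U-|\nabla U|^p/q$.
\begin{enumerate}
\item[(i)] In $\Omega\setminus Z$, the function $\Pi$ is positive and $w\in\mathbb D$. In all of $\Omega$, we have $U(z)\le|2z|^q/(2q)$.
\item[(ii)] The field $\sigma$ is locally Lipschitz in $\Omega$, and $|\sigma|k\le2+C|\nabla U|^p$ near $Z$.
\item[(iii)] The map $\Psi=z-\sigma$ satisfies $|D\Psi|^2\le-C_p\det D\Psi$ almost everywhere.
\end{enumerate}
\end{lemma}

The inequality $\Pi\ge0$ goes back to Payne and Philippin \cite{PP}. Part (iii) is the counterpart of the quasiregularity of $p$-harmonic gradients \cite{BI}.

\begin{proof}
In $\Omega\setminus Z$, let
\[
 \nu=\frac{\nabla U}{|\nabla U|},\qquad A=|\nabla U|^{p-2}\big(I+(p-2)\nu\otimes\nu\big),\qquad W=D\sigma=A\,D^2U .
\]

(i) Equation \eqref{eq:U} says that $\p_\nu|\sigma|+|\sigma|k=2$. Since $|\nabla U|^p=|\sigma|^q$, this gives $\p_\nu\Pi=|\sigma|^qk\ge0$. Descending gradient lines approach $Z$, where $\Pi=0$. Hence $\Pi\ge0$.

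Next, $\nabla\Pi=(2I-W^T)\nabla U$, and so $A\nabla\Pi=(p-1)(2\sigma-W\sigma)$. Because $\tr W=2$, we have
\[
 \dv(W\sigma)=\tr W^2=4-2\det W,\qquad W^T\nabla\Pi=(\det W)\nabla U .
\]
It follows that
\begin{equation}\label{eq:Pi}
 \dv(A\nabla\Pi)=2(p-1)\,\frac{W\nabla U}{|\nabla U|^2}\cdot\nabla\Pi .
\end{equation}
The set $\Omega\setminus Z$ is connected, and $k$ cannot vanish identically on a closed curve. So the strong maximum principle gives $\Pi>0$.

Consequently $d=(2qU)^{1/q}$ is $2$-Lipschitz, which is the stated bound on $U$, and $|\sigma|<d$ outside $Z$. Fix $z\notin Z$. By convexity, the ray from the origin in the direction $\nu(z)$ meets the level curve through $z$ within distance $z\cdot\nu(z)$. Hence $|\sigma|<d\le2z\cdot\nu$ at $z$. This says that $|\sigma|^2<2z\cdot\sigma$, that is, $w\in\mathbb D$.

(ii) By \eqref{eq:Phi}, $D^2U\ge-C\nabla U\otimes\nabla U$, with $C$ locally bounded in $\Omega$. The symmetric matrix $A^{1/2}D^2UA^{1/2}$ has trace $2$ and is bounded below by $-C|\nabla U|^pI$. It is therefore bounded above by $(2+C|\nabla U|^p)I$. Its tangential diagonal entry is $|\sigma|k$. It is conjugate to $W$ by the matrix $A^{1/2}$, whose condition number depends only on $p$. So $W$ is bounded off $Z$ on compact subsets of $\Omega$. Since $\sigma$ is continuous and vanishes on $Z$, it is locally Lipschitz.

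(iii) The same conjugation takes $D\Psi=I-W$ to a traceless symmetric matrix.
\end{proof}

\begin{prop}\label{prop:types}
If $p\ne2$, then $U$ is round, lobed, or flat. If $p<2$, then $U$ is round.
\end{prop}

\begin{proof}
By Lemma \ref{lem:convex}(i), Theorem \ref{thmhom} applies, and every blow-up is on the list in Proposition \ref{prop:list}. The set of blow-ups is connected, because it is the limit set of a continuous precompact curve. The list consists of finitely many disjoint compact rotation orbits. This proves the first claim.

If $p<2$, there are no lobed solutions. Suppose that $U$ is flat. Then $w(t_j,\cdot)$ converges to the loop \eqref{eq:flatloop} for some $t_j\to-\infty$, and the convergence is smooth away from the zeros of this loop. The loop runs twice clockwise around $\p\mathbb D$.

Fix a level curve $\Sigma=\p K_\delta$ with $0<\delta<M$. By Lemma \ref{lem:convex}(i), there is $s_0>0$ such that $E(w)>2s_0$ on $\Sigma$. Choose $\eta\not\equiv0$ supported in $(s_0,2s_0)$. Then $\oint_\Sigma w^*\vartheta=0$, because $\vartheta$ is closed on the topological disc $\{E>2s_0\}$. On the other hand, Stokes's theorem gives
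\[
 \oint_{t=t_j}w^*\vartheta\longrightarrow-2\int_{\mathbb D}\omega .
\]
We multiply \eqref{eq:pointwise} by $\eta(E)$ and integrate over the region between the circle $t=t_j$ and the radial graph $\Sigma$. In the limit we find
\[
 0\le2\pi\int\eta(s)\,ds-2\int_{\mathbb D}\omega .
\]
Since $\p\alpha/\p a>0$, the form $\omega$ is a nonnegative multiple of $da\wedge db$. By \eqref{eq:dE}, the contraction of $\rho\,d\alpha\wedge db$ with the vector field \eqref{eq:ode} is $-dE$. Using $E$ and the time along the orbits as coordinates, we get $\int_{\mathbb D}\omega=\int\eta(s)T(s)\,ds$. Thus
\[
 \int\eta(s)\big(\pi-T(s)\big)\,ds\ge0,
\]
which contradicts Lemma \ref{lem:zeta}.
\end{proof}

\section{Asymptotics at a flat point}\label{needle}

In this section $p>2$, so that $0<\mu<1$, and $U$ is a flat torsion solution. Let
\[
 f(r)=\min_{|e|=1}\ \sup_{B_r}|U-F_e| ,
\]
and let $e(r)$ be a minimizer. The function $f$ is continuous and nondecreasing, and $f(r)=o(r^q)$. It is positive, because $\Pi$ vanishes identically for $F_e$.

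\subsection{Exterior region}
The linearization of \eqref{eq:U} at $F$ is
\begin{equation}\label{eq:L0}
 \dv(A_0\nabla v)=0,\qquad A_0=|2y|^\mu\diag(1,p-1).
\end{equation}
Two of its solutions are
\[
 P=x^2-\frac{y^2}{2p-3},\qquad\Theta=xy|y|^{q-2}.
\]
The second arises from rotating $F$. We fix $0<\gamma<\min\{1,p-2\}$ such that $\mu(1+\gamma)<1-\gamma$.

\begin{lemma}\label{lem:linear}
Let $r_j\to0$ and $m_j>0$, with $\epsilon_j=m_jr_j^{-q}\to0$. Suppose that, in rotated coordinates which may depend on $j$, the functions
\[
 v_j(z)=m_j^{-1}(U-F)(r_jz)
\]
are bounded on each compact subset of $\RR^2$. Then
\begin{equation}\label{eq:error}
 \Big|\int A_0\nabla v_j\cdot\nabla\chi\Big|\le C_R\,\epsilon_j^\gamma\,\|\nabla\chi\|_\infty\qquad\text{for }\chi\in C^1_c(B_R),
\end{equation}
where $C_R$ depends only on $p$, $R$ and the bounds for $v_j$. A subsequence of $v_j$ converges, locally uniformly and weakly in $H^1_{loc}(|y|^\mu dz)$, to $cP+c'\Theta$ with $c\ge0$. Along it,
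\[
 f(Rr_j)/m_j\to cR^2\qquad\text{for every }R>0 .
\]
\end{lemma}

\begin{proof}
The solutions $U_j=U_{r_j}=F+\epsilon_jv_j$ have locally bounded gradients. We test the equation $\dv\big(S(\nabla U_j)-S(\nabla F)\big)=0$ with $\chi^2v_j$. This gives the Caccioppoli inequality for $v_j$ with the weight $(|\nabla U_j|+|\nabla F|)^{p-2}$, which is locally bounded and is at least $|2y|^\mu$. Therefore
\begin{equation}\label{eq:cacc}
 \int_{B_R}|y|^\mu|\nabla v_j|^2\le C_R,\qquad\int_{B_R}|\nabla v_j|^{1+\gamma}\le C_R .
\end{equation}
The second bound follows from the first by H\"older's inequality and the choice of $\gamma$. Since $DS$ is locally $\gamma$-H\"older continuous,
\[
 |S(\nabla U_j)-S(\nabla F)-\epsilon_jA_0\nabla v_j|\le C_R\,\epsilon_j^{1+\gamma}|\nabla v_j|^{1+\gamma}\quad\text{in }B_R .
\]
This proves \eqref{eq:error}.

By \eqref{eq:Phi}, the functions
\begin{equation}\label{eq:vtilde}
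 \tilde v_j(z)=m_j^{-1}\big(\Phi(U)-\Phi(F)\big)(r_jz)=(1+o(1))\,v_j(z)
\end{equation}
are convex in $x$. Hence they are locally uniformly Lipschitz in $x$. By \eqref{eq:cacc}, the average of $v_j(\cdot,y)-v_j(\cdot,y')$ over an $x$-interval of length $h$ is locally $O(h^{-1/2}|y-y'|^{(1-\mu)/2})$. Together, these facts give a common local modulus of continuity for the $v_j$, up to errors that tend to zero. So a subsequence converges in the stated sense to a function $v$. It is convex in $x$, and by \eqref{eq:error} it is an entire weak solution of \eqref{eq:L0}.

The weight $|y|^\mu$ belongs to the Muckenhoupt class $A_2$. By Fabes, Kenig and Serapioni \cite{FKS}, nonnegative solutions of \eqref{eq:L0} satisfy a scale-invariant Harnack inequality, so entire nonnegative solutions are constant. This applies to the second differences of $v$ in $x$. Hence $v_{xx}$ is a constant $2c\ge0$. The solution $v-cP$ is then affine in $x$, and \eqref{eq:L0} gives
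\[
 v=cP+c_0+c_1x+(c_2+c'x)\,y|y|^{q-2}.
\]
Since $U\ge0=U(0)$, we have $v(x,0)\ge0=v(0,0)$, and so $c_0=c_1=0$. The bound on $U$ in Lemma \ref{lem:convex}(i) gives $v(0,y)\le0$ for both signs of $y$. As $q-1<2$, this forces $c_2=0$.Finally, for $e=(\sin\tau,\cos\tau)$ we have $F_e=F+2^{q-1}\tau\Theta+o(\tau)$ on compact sets. The optimal angle in the definition of $f(Rr_j)$ is thus $O(\epsilon_j)$ modulo $\pi$, and
\[
 \frac{f(Rr_j)}{m_j}\longrightarrow\min_{c''\in\RR}\ \sup_{B_R}|cP+c''\Theta| .
\]
The supremum is a convex function of $c''$, and it is even because of the reflection $x\mapsto-x$. So the minimum equals $c\sup_{B_R}|P|=cR^2$.
\end{proof}

\begin{lemma}\label{lem:regular}
For every $R>0$, we have $f(Rr)/f(r)\to R^2$ as $r\to0$.
\end{lemma}

\begin{proof}
We first show that $f$ vanishes to finite order. As $r\to0$, the difference $U_r-F_{e(r)}$ tends to zero, smoothly away from the line $z\cdot e(r)=0$. Along a dyadic sequence of radii, we may choose the signs so that $e(r)-e(r/2)\to0$.

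After rescaling, \eqref{eq:Pi} is uniformly elliptic with bounded coefficients on $B_{3/4}(e(r))$. Harnack's inequality gives
\[
 \Pi\big(\tfrac r2e(\tfrac r2)\big)\ge C^{-1}\,\Pi\big(re(r)\big).
\]
So $\Pi(re(r))$ is bounded below by a power of $r$ along the sequence. The interior gradient estimate for $U-F_{e(2r)}$ gives $\Pi(re(r))\le Cf(2r)$. Hence $r^{-n}f(r)$ is unbounded as $r\to0$, for some $n>2$.

Fix a small $r_0$. Call $r$ \emph{good} if it maximizes $s^{-n}f(s)$ over $[r,r_0]$. There are arbitrarily small good radii. By homogeneity, for $R\ge1$,
\[
 \sup_{B_{Rr}}|U-F_{e(r)}|\le f(Rr)+R^q\big(f(Rr)+f(r)\big).
\]
Thus Lemma \ref{lem:linear} applies along any sequence of good radii $r_j\to0$, with $m_j=f(r_j)$. Taking $R=1$ there shows that $c=1$. This proves the lemma along good radii. Since $f$ is monotone, the convergence is locally uniform in $R$.

Now $R^{2-n}$ is strictly decreasing. So if $r$ is good and small, then $s^{-n}f(s)$ attains its maximum over $[r/4,r]$ at a point of $[r/4,r/2]$. That point is again good. By induction, every small radius is within a factor $4$ of a good one, and the lemma follows.
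\end{proof}

\begin{prop}\label{prop:exterior}
After a fixed rotation, \eqref{eq:expansion} holds with $\kappa>0$. Moreover,
\begin{equation}\label{eq:Ux}
 U_x=2\kappa x+o(|z|).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:regular}, the quantity $\epsilon(r)=r^{-q}f(r)$ satisfies $\epsilon(r/2)/\epsilon(r)\to2^{-\mu}<1$. For $s\in[\frac12,1]$ we have $\sup_{B_1}|F_{e(sr)}-F_{e(r)}|\le C\epsilon(r)$. Summing over dyadic scales, we see that $F_{e(r)}$ converges. After a rotation the limit is $F$, and
\[
 \sup_{B_r}|U-F|\le Cf(r).
\]

Let $v_r(z)=(U-F)(rz)/f(r)$. By Lemmas \ref{lem:linear} and \ref{lem:regular}, every limit of $v_r$ has the form $P+c'\Theta$ and is bounded by $C|z|^2$. Since $\Theta$ has degree $q<2$, we have $c'=0$. Thus $v_r\to P$.

It remains to show that $r^{-2}f(r)$ has a finite positive limit. Let $\varrho^2=x^2+y^2/(p-1)$, so that $A_0\nabla\varrho=|2y|^\mu z/\varrho$. Using $z\cdot\nabla P=2P$, one checks that
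\[
 \Gamma=\varrho^{-4-\mu}P
\]
is a smooth weak solution of \eqref{eq:L0} in $\RR^2\setminus\{0\}$. Let $\chi_s=\chi(\varrho/s)$, where $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
 J(v,s)=\int A_0(\Gamma\nabla v-v\nabla\Gamma)\cdot\nabla\chi_s,\qquad \mathcal J(r)=J(U-F,r).
\]
Scaling gives $\mathcal J(sr)=r^{-2}f(r)\,J(v_r,s)$. Also,
\[
 J(v_r,1)\longrightarrow J(P,1)=-\int P^2\,A_0\nabla\varrho^{-4-\mu}\cdot\nabla\chi_1<0 .
\]
For $s\in[\frac12,1]$, the equation for $\Gamma$ and the estimate \eqref{eq:error} yield
\[
 J(v_r,1)-J(v_r,s)=\int A_0\nabla v_r\cdot\nabla\big(\Gamma(\chi_1-\chi_s)\big)=O\big(\epsilon(r)^\gamma\big).
\]
Hence $\mathcal J(sr)/\mathcal J(r)=1+O(\epsilon(r)^\gamma)$. These errors are summable over dyadic scales, so $\mathcal J(r)$ has a finite nonzero limit. Therefore $r^{-2}f(r)\to\kappa\in(0,\infty)$, which gives \eqref{eq:expansion}.

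The functions $\tilde v_r$, defined as in \eqref{eq:vtilde}, are convex in $x$ and converge locally uniformly to $P$. So their $x$-derivatives converge locally uniformly to $2x$. This is \eqref{eq:Ux}.
\end{proof}

In particular $Z=\{0\}$. Since $y^2=o(|y|^q)$, the convex sets $K_\delta$ have the limit shape stated in Theorem \ref{thmmain}(C)(3).

\subsection{Interior region}

\begin{prop}\label{prop:interior}
Statements \textup{(1)} and \textup{(2)} of Theorem \ref{thmmain}\textup{(C)} hold.
\end{prop}

\begin{proof}
The limit shape shows that $z_\delta=\big((\delta/\kappa)^{1/2},0\big)+o(\delta^{1/2})$. Also $\lambda_\delta=o(\delta^{1/2})$, because $p>2$. Consider the following solutions of \eqref{eq:U}:
\[
 \hat U_\delta(z)=\lambda_\delta^{-q}\big(U(z_\delta+\lambda_\delta z)-\delta\big).
\]
Since $\lambda_\delta^{q-1}=(4\kappa\delta)^{1/2}$, equation \eqref{eq:Ux} gives $\p_x\hat U_\delta\to1$ locally uniformly. At the origin, $\hat U_\delta=\p_y\hat U_\delta=0$.

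The Lipschitz constant of $\sigma$ is invariant under this rescaling. By Lemma \ref{lem:convex}(ii), the gradients $\nabla\hat U_\delta$ are therefore locally bounded. So subsequences of $\hat U_\delta$ converge smoothly, and each limit is a solution of the form $x+\tilde G(y)$ with $\tilde G(0)=\tilde G'(0)=0$. Integrating \eqref{eq:U} once shows that $\tilde G=G$. The other tip is treated in the same way. This proves (2), and shows that $k(z_\delta)=(2+o(1))/\lambda_\delta$.

By Lemma \ref{lem:convex}(ii), the upper bound in (1) follows once we know that
\[
 |\nabla U|\ge(1-o(1))(4\kappa\delta)^{1/2}\quad\text{on }\p K_\delta .
\]
Take a sequence of points $(x,y)\in\p K_\delta$, with $\delta\to0$, whose coordinates, normalized as in (3), converge to $(\hat x,\hat y)$. If $\hat y=0$, then $|\hat x|=1$, and the bound follows from \eqref{eq:Ux}. If $\hat y\ne0$, then $U(x,0)/\delta\to\hat x^2<1$. The convexity of $\Phi(U)$ in $y$ then gives
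\[
 |U_y|\ge c\,\delta/|y|\ge c'\delta^{1/p}
\]
along the sequence, with $c,c'>0$. This is much larger than $\delta^{1/2}$.
\end{proof}

\section{Counting sign changes}\label{count}

In this section $p>2$. A function \emph{alternates six times} on a closed curve if it is alternately positive and negative at six points taken in cyclic order. The next lemma is a form of Rad\'o's classical argument.

\begin{lemma}\label{lem:rado}
Let $D\ni0$ be a bounded convex domain, and let $v\in C(\overline D)$ be the difference of two solutions of \eqref{eq:U}. Suppose that $m_j^{-1}v(r_j\,\cdot)\to V$ locally uniformly on $\RR^2$, where $r_j\to0$ and $m_j>0$. Suppose also that $V=V_0+o(|z|^d)$ as $z\to0$, where $V_0$ is continuous, is homogeneous of degree $d>0$, and alternates six times on the unit circle. Then $v$ alternates six times on $\p D$.
\end{lemma}

\begin{proof}
Choose unit vectors $e_1,\dots,e_6$ in cyclic order, and $s_1>0$, such that $(-1)^iV(se_i)>0$ for $0<s\le s_1$. Then choose $s_0<s_1$ with
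\[
 \sup_{B_{s_0}}|V|<\min_i|V(s_1e_i)| .
\]
Fix a large $j$, let $B$ be the closed disc of radius $r_js_0$, and put $m=\max_B|v|$. Then $(-1)^iv$ is positive on the segment from $r_js_0e_i$ to $r_js_1e_i$, and exceeds $m$ at its outer end.

By the comparison principle, the component of $\{(-1)^iv>m\}$ in $\overline D$ that contains this end must reach $\p D$. It does not meet $B$. We thus obtain six paths from $\p B$ to $\p D$, with $(-1)^iv>0$ on the $i$th path. Paths of opposite sign are disjoint.

If two paths of the same sign met, then parts of them and a chord of $B$ would form a Jordan curve. This curve would enclose the starting point of a path of the opposite sign, which could then not reach $\p D$. So all six paths are disjoint, and they arrive at $\p D$ in their original cyclic order.
\end{proof}

\begin{prop}\label{prop:six}
Let $U$ and $\tilde U$ correspond to bounded convex domains $\Omega$ and $\tilde\Omega$, each with its maximum point at the origin. Suppose that $U$ is not flat and that $U\not\equiv U_\circ$.
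\begin{enumerate}
\item[(i)] The function $U-U_\circ$ alternates six times on $\p D$, for every convex domain $D$ with $0\in D\subset\Omega$.
\item[(ii)] Suppose that $U$ and $\tilde U$ are both round, or both $\ell$-lobed with the same $\ell$. Then every neighborhood of the identity contains a rotation $O$ such that $U\circ O^{-1}-\tilde U$ alternates six times on $\p(O\Omega\cap\tilde\Omega)$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case we verify the hypotheses of Lemma \ref{lem:rado}.

\emph{The lobed case.} Let $H$ be a blow-up of $U$. Its orbit surrounds $w=1$, so it crosses the real axis on both sides of $1$. At these crossings $\alpha=a^{q-1}$. Hence $H-U_\circ=|z|^q(\alpha-1)/q$ takes both signs in each of its $\ell\ge3$ periods. This proves (i).

For (ii), take blow-ups $H$ and $\tilde H$ along a common sequence. They differ by a rotation. On the unit circle, $H\circ O^{-1}-\tilde H$ has period $2\pi/\ell$ and mean zero. It cannot vanish identically for all $O$ near the identity. When it does not vanish, it alternates six times.

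\emph{The round case.} For (i), we put $\tilde U=U_\circ$ in what follows. Let
\[
 g(r)=\sup_{B_r}\big(|U-U_\circ|+|\tilde U-U_\circ|\big)=o(r^q).
\]
By Lemma \ref{lem:convex}(ii) and (iii), the complex conjugate of $\Psi=z-\sigma$ is quasiregular in $\Omega$. It vanishes at $0$, and it is not constant because $U\not\equiv U_\circ$. Such a map is a holomorphic function composed with a quasiconformal homeomorphism, and the inverse of the latter is locally H\"older continuous \cite{AIM}. So $|\Psi|$ is bounded below near $0$ by a power of $|z|$. Since
\[
 |\Psi(z)|\le C|\nabla(U-U_\circ)(z)|\le C|z|^{-1}g(2|z|),
\]
the quotient $r^{-n}g(r)$ is unbounded for some $n>q$.

The linearization of \eqref{eq:U} at $U_\circ$ is
\begin{equation}\label{eq:Lround}
 (p-1)(V_{tt}+\mu V_t)+V_{\theta\theta}=0 .
\end{equation}
Its separated solutions are $|z|^{d_l}e^{\pm il\theta}$ and $|z|^{-\mu-d_l}e^{\pm il\theta}$, where $d_l\ge0$ and
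\[
 (p-1)\,d_l(d_l+\mu)=l^2 .
\]
Because $(p-1)q(q+\mu)=2p>4$, we have $d_2<q$. Fix $d\in(d_2,q)$ and a small $r_0$.

Let $r_j$ maximize $g(r)/(j^{-1}r^d+r^n)$ over $(0,r_0]$. The maxima tend to infinity, so $r_j\to0$. By maximality,
\[
 g(Rr_j)\le\max\{R^d,R^n\}\,g(r_j)\qquad\text{whenever }Rr_j\le r_0 .
\]
Along a subsequence, the functions $(U-U_\circ)(r_j\,\cdot)/g(r_j)$ and $(\tilde U-U_\circ)(r_j\,\cdot)/g(r_j)$ therefore converge locally uniformly on $\RR^2$. The limits $V$ and $\tilde V$ are not both zero. They solve \eqref{eq:Lround} away from the origin, and they are bounded by $|z|^d$ in $B_1$.

Since $d>d_2$, their Fourier series contain only the terms $|z|^{d_l}e^{\pm il\theta}$ with $l\ge3$. In any nonzero series of this kind, the lowest term dominates as $z\to0$ and alternates six times. This proves (i). For (ii), note that $V\circ O^{-1}-\tilde V$ is a series of the same kind. It cannot vanish for all $O$ near the identity, since that would force $V=\tilde V=0$.
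\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Part (A) and the trichotomy in (B) are Proposition \ref{prop:types}. The round and lobed cases occur for the convex domains $\{U_\circ<1\}$ and $\{H_\ell<1\}$. Part (C) follows from Propositions \ref{prop:exterior} and \ref{prop:interior}. In every case $Z=\{0\}$. So the maximum point is unique, and it depends continuously on $\Omega$. It remains to prove the assertions about $\mathscr G$.

\emph{The four-point condition.} Suppose that $\p\Omega$ meets each circle in at most four points. On $\p\Omega$, the function $U-U_\circ=M-|z|^q/q$ then has at most four zeros. By Proposition \ref{prop:six}(i), $U$ is flat.

\emph{Openness.} On the unit circle, $F-U_\circ=(2^{q-1}|\sin\theta|^q-1)/q$ has exactly four zeros, and they are simple. If $\Omega\in\mathscr G$, the same is true of $U-U_\circ$ on some small circle. Let $\tilde\Omega$ be close to $\Omega$, and translate it so that its maximum point is the origin. Then $\tilde U$ is $C^1$-close to $U$ on this circle, so $\tilde U-U_\circ$ has exactly four zeros there. By Proposition \ref{prop:six}(i), $\tilde\Omega\in\mathscr G$.

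\emph{Density.} It suffices to approximate a domain $\Omega$ whose support function $h$ is smooth and satisfies $h''+h>0$. For small $\epsilon$ and $c$, the function $h+\epsilon\cos2\varphi+c$ is the support function of a domain of the same kind. The maximum of the corresponding torsion function is continuous in $(\epsilon,c)$. By comparison with a dilate, it is strictly increasing in $c$. So we can choose $c(\epsilon)\to0$ such that this maximum equals $M$.

Translate the resulting domain so that its maximum point is the origin, and call it $\Omega_\epsilon$. Then $\Omega_\epsilon\to\Omega$. For $\epsilon\ne\epsilon'$, the support functions of $\Omega_\epsilon$ and $\Omega_{\epsilon'}$ differ by a trigonometric polynomial of degree exactly two. We claim that the solutions belonging to these two domains cannot both be round, or both be $\ell$-lobed with the same $\ell$.

Suppose that they are. At most one of them is $U_\circ$, so after relabeling we may apply Proposition \ref{prop:six}(ii). Let $O$ be a rotation that it provides. Let $h_1,h_2$ be the support functions, and $\varrho_1,\varrho_2$ the radial functions, of $O\Omega_\epsilon$ and $\Omega_{\epsilon'}$.

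A trigonometric polynomial of degree two has at most four zeros, counted with multiplicity. By Rolle's theorem, any function that is sufficiently $C^4$-close to it has at most four zeros. Taking $O$ close to the identity, we may therefore assume that $h_2-h_1$ has at most four zeros.

The two torsion functions have the same maximum. So on the boundary of $O\Omega_\epsilon\cap\Omega_{\epsilon'}$, the difference in Proposition \ref{prop:six}(ii) has the sign of $\varrho_2-\varrho_1$. Hence $\varrho_2/\varrho_1$ has six critical points, in cyclic order, at which its values lie alternately above and below $1$. At each of them the two boundaries have the same outer normal, and $h_2/h_1$ evaluated at that normal equals $\varrho_2/\varrho_1$. The Gauss map preserves cyclic order. So $h_2-h_1$ has at least six zeros, and this contradiction proves the claim.

There are only finitely many admissible values of $\ell$. Thus $\Omega_\epsilon\in\mathscr G$ for all but finitely many small $\epsilon$, and $\mathscr G$ is dense.
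\end{proof}

\end{document}
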